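# Smooth convergence of interfaces for the fractional Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s\in(0,1/2)$. Millot, Sire and Wang proved that the level sets of bounded-energy solutions of $(-\Delta)^su+\varepsilon^{-2s}W'(u)=0$ converge in the Hausdorff sense to a stationary nonlocal minimal surface. We prove that, outside a closed set of codimension at least two, they converge in $C^\infty$ with multiplicity one. No stability is assumed, and $W$ is only $C^2$. We also prove convergence of the total variation and find the exact asymptotics of the potential energy. For $s\ge1/4$ we identify the first correction to the limit equation, which is a multiple of the classical mean curvature.

## 1. Introduction

Let $n\ge2$, $s\in(0,1/2)$ and $a=1-2s$. Write
$$(-\Delta)^su(x)=\gamma_{n,s}\int\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy,\qquad \gamma_{n,s}=\frac{s4^s\,\Gamma(n/2+s)}{\pi^{n/2}\,\Gamma(1-s)}.$$
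As in [MSW], $W\in C^2(\mathbb R;[0,\infty))$ vanishes exactly at $\pm1$, $W''(\pm1)>0$, and $C^{-1}(|t|^{p-1}-1)\le|W'(t)|\le C(|t|^{p-1}+1)$ for some $p>1$. In particular, $tW'(t)>0$ for $|t|>1$.

We work under the hypotheses of [MSW, Theorem 1.1]. The open set $\Omega\subset\mathbb R^n$ is smooth and bounded, $\varepsilon_k\downarrow0$, and $u_k$ is a weak solution, with $\varepsilon=\varepsilon_k$, of
$$(-\Delta)^su+\varepsilon^{-2s}W'(u)=0\quad\text{in }\Omega. \tag{1.1}$$
The exterior data are locally Lipschitz, uniformly bounded, and converge in $L^1_{\rm loc}$ to a function of modulus one. The energies
$$\frac{\gamma_{n,s}}4\iint_{\mathbb R^{2n}\setminus(\Omega^c)^2}\frac{|u_k(x)-u_k(y)|^2}{|x-y|^{n+2s}}\,dx\,dy+\varepsilon_k^{-2s}\int_\Omega W(u_k)$$
are uniformly bounded. Put
$$\beta_k=\varepsilon_k^{4s}\ \ (s<\tfrac14),\qquad \beta_k=\varepsilon_k|\log\varepsilon_k|\ \ (s=\tfrac14),\qquad \beta_k=\varepsilon_k\ \ (s>\tfrac14).$$

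### Previous results

Millot, Sire and Wang [MSW] proved that a subsequence converges to $u_*=\chi_E-\chi_{E^c}$ in $L^2_{\rm loc}(\mathbb R^n)$, and in $H^{s'}_{\rm loc}(\Omega)$ for $s'<\min(2s,1/2)$. The set $\Sigma=\partial E\cap\Omega$ is stationary for the fractional perimeter $P_{2s}$. The level sets of $u_k$ converge locally to $\Sigma$ in the Hausdorff sense, and locally $\int W(u_k)=O(\varepsilon_k^{\min(4s,\alpha)})$ for every $\alpha<1$.

Let $\mathrm{Reg}$ be the set of points of $\Sigma$ at which $E$ has a half-space as a tangent cone, and let $\mathrm{Sing}=\Sigma\setminus\mathrm{Reg}$. By [MSW], $\dim_{\mathcal H}\mathrm{Sing}\le n-2$. The strongest later results that I know are the following.

- Wang, Wei and Wu [WWW] proved the optimal volume bound for neighbourhoods of the transition set and the local upper bound $\int W(u_k)\le C\beta_k$. They also proved that $\Sigma$ is rectifiable with locally finite $\mathcal H^{n-1}$-measure.
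- K. Wang and Y. Wang [WW] proved that a stationary nonlocal minimal surface is smooth near its regular points. This concerns the limit $\Sigma$, not the solutions $u_k$.
- Dipierro, Serra and Valdinoci [DSV] proved improvement of flatness for solutions of (1.1). It places flat transition sets near a $C^{1,\alpha}$ graph, up to an error that is a power of $\varepsilon$. They deduced a Liouville theorem, which we use.
- Uniform $BV$ bounds were proved for stable solutions by Cabré, Cinti and Serra [CCS], and for solutions of bounded Morse index by Caselli, Florit-Simon and Serra [CFS].

### The new result

Let $g$ be the one-dimensional layer [PSV]. It satisfies $(-\Delta)^sg+W'(g)=0$, $g'>0$, $g(0)=0$ and $g(\pm\infty)=\pm1$. Set
$$\sigma=\int_{\mathbb R}W(g)\,dt\quad(s>\tfrac14),\qquad \sigma=\frac1\pi\Big(\frac1{W''(1)}+\frac1{W''(-1)}\Big)\quad(s=\tfrac14).$$
The first inner variation of the fractional Dirichlet energy along $\zeta\in C^1_c(\Omega;\mathbb R^n)$ is
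$$\delta\mathcal E(v)[\zeta]=\frac{\gamma_{n,s}}4\iint|v(x)-v(y)|^2K_\zeta(x,y)\,dx\,dy,$$
where
$$K_\zeta(x,y)=\frac{\operatorname{div}\zeta(x)+\operatorname{div}\zeta(y)}{|x-y|^{n+2s}}-(n+2s)\frac{(x-y)\cdot(\zeta(x)-\zeta(y))}{|x-y|^{n+2s+2}}.$$
For $v=\chi_F-\chi_{F^c}$ it equals $2\gamma_{n,s}\,\delta P_{2s}(F)[\zeta]$.

**Theorem.** *Along the subsequence given by [MSW, Theorem 1.1], the following hold.*

**(A) Smooth convergence.** *Every $x_0\in\mathrm{Reg}$ has, after a rotation, a cylindrical neighbourhood $\mathcal C$ in which $\Sigma$ is the graph of a smooth function $h$. For large $k$, in $\mathcal C$,*
$$\partial_nu_k\asymp|\nabla u_k|\asymp\frac{\varepsilon_k^{2s}}{(\varepsilon_k+\operatorname{dist}(x,\{u_k=0\}))^{1+2s}},$$
*with constants independent of $k$. Given $t_0<1$, for large $k$ each set $\{u_k=t\}\cap\mathcal C$ with $|t|\le t_0$ is the graph of a single smooth function $h_k^t$. For every $j$,*
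$$h^t_k\to h\quad\text{in }C^j_{\rm loc},\ \text{uniformly for }|t|\le t_0.$$

**(B) Total variation.** *The sequence $u_k$ is bounded in $BV_{\rm loc}(\Omega)$, and*
$$|\nabla u_k|\,dx\rightharpoonup2\,\mathcal H^{n-1}\llcorner\Sigma$$
*as Radon measures on $\Omega$. Moreover, $u_k\to u_*$ in $W^{s',p}_{\rm loc}(\Omega)$ whenever $p\ge1$ and $0<s'p<1$. In particular, $u_k\to u_*$ in $H^{s'}_{\rm loc}(\Omega)$ for every $s'<1/2$.*

**(C) Potential energy.** *If $s\ge1/4$, then*
$$\beta_k^{-1}W(u_k)\,dx\rightharpoonup\sigma\,\mathcal H^{n-1}\llcorner\Sigma\quad\text{on }\Omega.$$
*If $s<1/4$, then $\beta_k^{-1}W(u_k)\to|(-\Delta)^su_*|^2/(2W''(u_*))$ in $L^1_{\rm loc}(\Omega)$.*

**(D) Correction to the limit equation.** *Let $\Omega'\Subset\Omega$ be open. Put $\bar u_k=\operatorname{sgn}u_k$ in $\Omega'$ and $\bar u_k=u_k$ elsewhere. For $\zeta\in C_c^1(\Omega'\setminus\mathrm{Sing};\mathbb R^n)$ we have $\delta\mathcal E(\bar u_k)[\zeta]=O(\varepsilon_k^{-2s}\beta_k)$. If $s\ge1/4$, then*
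$$\frac{\varepsilon_k^{2s}}{\beta_k}\,\delta\mathcal E(\bar u_k)[\zeta]\longrightarrow\frac{2s\,\sigma}{1-2s}\int_\Sigma\operatorname{div}_\Sigma\zeta\,d\mathcal H^{n-1}.$$

Part (D) concerns the nonlocal mean curvature of $\{u_k=0\}$, with the far field frozen. For $s\geq 1/4$ it is, weakly and to leading order, an explicit multiple of the classical mean curvature of $\Sigma$.

The range in (B) is optimal, because a jump across a hypersurface is not in $W^{1/p,p}$ for $p>1$. The exceptional set in (A) cannot be removed. To see this, let $W$ be even and $\Omega$ a ball centred at $0$, and minimize among functions odd in both $x_1$ and $x_2$, with exterior data tending to $\operatorname{sgn}(x_1x_2)$. The resulting solutions have bounded energy and vanish on $\{x_1x_2=0\}$.

**Method.** Let $U$ be the extension of $u$. The unit vector $\nu=\nabla_xU/|\nabla_xU|$ is a harmonic map for the weight $z^a|\nabla_xU|^2$, and its equation contains neither $W$ nor $\varepsilon$. We determine this weight up to constants and then estimate all tangential derivatives of $\nu$ by blow-up.

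The use of quotients of derivatives comes from work on De Giorgi's conjecture [BCN, AC]. The blow-up scheme follows Simon [Si], with the doubling argument of [PQS]. We do not use [WWW] or [WW]. The volume bound of [WWW], and the smoothness of $\mathrm{Reg}$ for Allen–Cahn limits, are recovered along the way.

## 2. Notation and quoted results

Points of $\mathbb R^{n+1}_+$ are written $X=(x,z)$. We write $D_r(x)$ for balls in $\mathbb R^n$ and $B_r^+(x)$ for half-balls centred at $(x,0)$. Test functions are Lipschitz and compactly supported, and need not vanish on $\{z=0\}$. The spaces $H^1$ carry the weight $z^a$. Local spaces include the flat boundary unless stated otherwise.

All solutions satisfy $|u|\le b$ on $\mathbb R^n$ for a fixed $b\geq 1$. For the sequence in the Theorem this is [MSW, Corollary 3.10]. The Caffarelli–Silvestre extension $U$ of $u$ [CS] satisfies $|U|\le b$ and
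$$\operatorname{div}(z^a\nabla U)=0,\qquad d_s\lim_{z\downarrow0}z^a\partial_zU=\varepsilon^{-2s}W'(u)\ \text{ on }\Omega,$$
where $d_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. For $D_r(x)\subset\Omega$ set
$$\Theta_U(x,r)=r^{2s-n}\Big(\frac{d_s}2\int_{B_r^+(x)}z^a|\nabla U|^2+\varepsilon^{-2s}\int_{D_r(x)}W(u)\Big).$$
For sharp-interface limits the potential term is omitted. We use the following results.

**(F1)** [MSW, Theorem 3.3 and its proof.] For some $\alpha_0\in(0,1)$, the functions $U$ and $\nabla_xU$ are locally $C^{0,\alpha_0}$ up to $\Omega$. If $\varepsilon=1$ and $D_2\subset\Omega$, their norms on $B_1^+$ are bounded in terms of $n,s,W,b$. In particular, (1.1) holds pointwise.

**(F2)** [MSW, Lemma 4.2, Corollaries 2.14 and 3.5.] The function $r\mapsto\Theta_U(x,r)$ is nondecreasing, and
$$\delta\mathcal E(u)[\zeta]+\varepsilon^{-2s}\int W(u)\operatorname{div}\zeta=0.$$

**(F3)** [MSW, Theorem 4.1.] Suppose that $\varepsilon_k\to0$ and that $\Theta_{U_k}(x,r)$ is bounded in $k$ whenever $D_r(x)\Subset\Omega$. Along a subsequence:

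- $U_k\to U_*$ strongly in $H^1_{\rm loc}$ and smoothly in $\{z>0\}$, and $\varepsilon_k^{-2s}W(u_k)\to0$ in $L^1_{\rm loc}(\Omega)$;
- $U_*$ is stationary, with trace $u_*=\chi_E-\chi_{E^c}$ on $\Omega$;
- $u_k\to u_*$ locally uniformly off $\Sigma=\partial E\cap\Omega$;
- for $|t|<1$, $\{u_k=t\}\to\Sigma$ locally in the Hausdorff sense.

We call a sequence that converges in this way *admissible*. The sequence in the Theorem is admissible [MSW, proof of Theorem 5.1]. Subsequences of admissible sequences are admissible, so all sequential statements below also hold along subsequences.

**(F4)** [MSW, Lemmas 6.2, 6.13, 6.16, 6.22 and Theorem 6.25.] Let $\theta$ be the density of a half-space. For the limits in (F3), $\Theta_{U_*}(x,r)$ is nondecreasing in $r$. On $\Sigma$ we have $\Theta_{U_*}(x,0+)\ge\theta$, with equality exactly on $\mathrm{Reg}$. Also $\dim_{\mathcal H}\mathrm{Sing}\le n-2$. An entire limit with $\Theta_{U_*}(0,r)=\theta$ for all $r$ is the extension of $\operatorname{sgn}(e\cdot x)$ for a unit vector $e$.

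**(F5)** [DSV, Theorem 1.2.] Let $u:\mathbb R^n\to(-1,1)$ be an entire solution. Suppose that every sequence $R_j\to\infty$ has a subsequence along which $u(R_jx)\to\operatorname{sgn}(e\cdot x)$ locally uniformly off $e^\perp$, for some unit vector $e$. Then $u$ depends on one Euclidean variable only. (This hypothesis implies the asymptotic flatness assumed in [DSV], where the direction may depend on the scale.)

**(F6)** [TTV, Theorem 1.1.] Let $A>0$ and $F$ be $C^{0,\alpha_0}$ on a closed half-ball. If $v\in H^1$ satisfies $\int z^aA(\nabla v-F)\cdot\nabla\varphi=0$ for all test functions, then $v\in C^{1,\alpha_0}_{\rm loc}$ up to the flat boundary.

We often use the Robin problem
$$d_s\int z^a\nabla\psi\cdot\nabla\varphi+\int_{\{z=0\}}V\psi\varphi=0. \tag{2.1}$$
By (F1) and Caccioppoli's inequality for difference quotients, each $\partial_{x_i}U$ belongs to $H^1_{\rm loc}$ and solves (2.1) with $V=\varepsilon^{-2s}W''(u)$.

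Fix $\tau\in(0,1/2)$ and $\kappa>0$ such that $W''(t)\ge\kappa$ when $||t|-1|\le\tau$. Define
$$\mathcal T=\{x\in\Omega:||u(x)|-1|\ge\tau\},\qquad \ell(x)=\operatorname{dist}(x,\mathcal T\cup\Omega^c),$$
$$\rho(x,z)=\varepsilon+\ell(x)+z,\qquad \Pi=(z+\varepsilon)^{2s}\rho^{-1-2s}.$$
A subscript $k$ refers to $u_k$. For an admissible sequence, $\mathcal T_k\to\Sigma$ locally in the Hausdorff sense.

## 3. A two-sided gradient bound

**Lemma 1.** *Let $\psi\in H^1\cap C^0$ be a subsolution of (2.1) in $B_r^+$, where $V$ is bounded and $V\ge\kappa\varepsilon^{-2s}$. If $\psi\le M$ with $M\ge0$, then $\psi(0,z)\le CM((z+\varepsilon)/r)^{2s}$.*

*Proof.* Scale to $r=1$. Put $c=n/(1+a)$ and
$$\Phi=|x|^2-cz^2+(1+c)\big(z^{2s}+2sd_s\kappa^{-1}\varepsilon^{2s}\big).$$
Then $\operatorname{div}(z^a\nabla\Phi)=0$ and $\Phi\ge|X|^2$ in $B_1^+$. On $D_1$ we have $d_s\lim z^a\partial_z\Phi\le V\Phi$. Testing with $(\psi-M\Phi)_+$ gives $\psi\le M\Phi$. ∎

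**Lemma 2.** *If $u$ solves (1.1) and $D_{2\varepsilon}(x)\subset\Omega$, then*
$$|\nabla_xU(x,z)|\le C\,\Pi(x,z),\qquad ||u(x)|-1|\le C(1+\ell(x)/\varepsilon)^{-2s}.$$

*Proof.* Interior estimates and (F1) give $|\nabla_xU|\le C/(z+\varepsilon)$. This proves the first bound when $\ell(x)\le8(z+\varepsilon)$. The second bound is trivial when $\ell(x)\le8\varepsilon$.

In the remaining cases, translate and scale so that $x=0$ and $\ell(0)=1$. There is $\iota\in\{\pm1\}$ with $|u-\iota|<\tau$ on $D_1$. The function $U-\iota$ solves (2.1) with $V=\varepsilon^{-2s}W'(u)/(u-\iota)\ge\kappa\varepsilon^{-2s}$. Lemma 1 gives the second bound.

Caccioppoli's inequality for $U-\iota$ gives $\int_{B_{3/4}^+}z^a|\nabla U|^2\le C$. Since $W''(u)>0$ on $D_1$, the even reflection of $|\partial_{x_i}U|$ is a subsolution for $\operatorname{div}(|z|^a\nabla\,\cdot\,)$. The local boundedness theorem of [FKS] gives $|\partial_{x_i}U|\le C$ on $B^+_{1/2}$. Now apply Lemma 1 to $\pm\partial_{x_i}U$. ∎

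Let $S(t,z)$ and $G(t,z)$ be the extensions of $\operatorname{sgn}t$ and $g(t)$. Then
$$\partial_tS=\frac{c\,z^{2s}}{(t^2+z^2)^{(1+2s)/2}},\qquad 0<\partial_tG\le\frac C{1+|(t,z)|}, \tag{3.1}$$
and $\partial_tG$ is continuous and positive on the closed half-plane. The upper bound for $\partial_tG$ comes from Lemma 2.

**Until the end of Section 5, $(u_k)$ is admissible and $x_0\in\mathrm{Reg}$.**

**Lemma 3.** *Let $y_k\in\mathcal T_k$, $y_k\to x_0$, $r_k\to0$ and $\varepsilon_k/r_k\to\lambda\in[0,\infty)$. Put $\hat U_k(X)=U_k((y_k,0)+r_kX)$. Along a subsequence, for some unit vector $e$:*

1. *if $\lambda=0$, then $\hat U_k\to S(e\cdot x,z)$ in the sense of (F3);*
2. *if $\lambda>0$, then $\hat U_k\to G(e\cdot x/\lambda+t_1,z/\lambda)$ for some $t_1$. The functions and their $x$-gradients converge locally uniformly up to $\{z=0\}$.*

*Proof.* Fix $R>0$ and a small $r>0$. By (F2) and (F3),
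$$\limsup_k\Theta_{\hat U_k}(0,R)\le\lim_k\Theta_{U_k}(y_k,r)=\Theta_{U_*}(x_0,r).$$
Letting $r\downarrow0$ shows that the left side is at most $\theta$.

If $\lambda=0$, apply (F3) on larger and larger balls. The origin lies on the limit interface, because it lies in each rescaled transition set. Hence the density ratio of the limit at $0$ equals $\theta$ at every radius, and (F4) applies.

If $\lambda>0$, we may scale so that $\lambda=1$. By (F1), a subsequence converges in the stated sense to the extension $\hat U$ of a bounded entire solution $\hat u$. We have $||\hat u(0)|-1|\ge\tau$ and $\Theta_{\hat U}(0,R)\le\theta$ for all $R$.

If $\sup\hat u>1$, a limit of translates of $\hat u$ attains this supremum. This contradicts the equation, since $W'>0$ on $(1,\infty)$. The same argument applies to the infimum, so $|\hat u|\le1$. If $\hat u(x)=\pm1$ somewhere, then $(-\Delta)^s\hat u(x)=0$ forces $\hat u\equiv\pm1$, which is excluded. Thus $|\hat u|<1$.

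The argument for $\lambda=0$ applies to every blow-down of $\hat u$. By (F5), $\hat u(x)=\tilde g(e\cdot x)$. The form of the blow-downs shows that $\tilde g(\pm\infty)=\pm1$, after choosing the sign of $e$.

We identify $\tilde g$ by sliding. If $g(\cdot+t)-\tilde g$ is negative somewhere, it has a negative minimum at a point $p_t$. The equation gives $W'(g(p_t+t))>W'(\tilde g(p_t))$, although $g(p_t+t)<\tilde g(p_t)$. Since $W'$ increases near $\pm1$, we get $\tilde g(p_t)>-1+\tau$ and $g(p_t+t)<1-\tau$. Hence $-C\le p_t\le C-t$.

It follows that $g(\cdot+t)\ge\tilde g$ for large $t$. Let $t_1$ be the least such $t$. The points $p_t$ stay bounded as $t\uparrow t_1$, so $g(\cdot+t_1)$ touches $\tilde g$. The equation at the contact point forces $\tilde g=g(\cdot+t_1)$. ∎

**Lemma 4.** *There are $r_0,c>0$ such that, for large $k$,*
$$c\,\Pi_k\le|\nabla_xU_k|\le C\,\Pi_k\quad\text{on }\overline{B^+_{r_0}(x_0)}. \tag{3.2}$$

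*Proof.* Suppose that $|\nabla_xU_k(X_k)|/\Pi_k(X_k)\to0$ along a subsequence, with $X_k=(x_k,z_k)\to(x_0,0)$ and $z_k\ge0$. Let $y_k\in\mathcal T_k$ be nearest to $x_k$, and apply Lemma 3 with $r_k=\rho_k(X_k)\to0$. Hats denote rescaled quantities. We may assume that $\hat X_k\to(\hat x,\hat z)$, where $\lambda+|\hat x|+\hat z=1$. Our assumption becomes
$$|\nabla_x\hat U_k(\hat X_k)|=o\big((\hat z_k+\hat\varepsilon_k)^{2s}\big). \tag{3.3}$$
If $\lambda>0$ or $\hat z>0$, this contradicts Lemma 3 and (3.1).

Otherwise $\hat\ell_k\ge1/4$ on $D_{1/2}(\hat x_k)$ for large $k$. Choose $c_1>0$ with $\partial_tS\ge c_1z^{2s}$ for $|(t,z)|\le2$, and put $c_2=2sd_s/\max_{[-b,b]}|W''|$. Then
$$\psi_k=c_1(z^{2s}+c_2\hat\varepsilon_k^{2s})-\partial_e\hat U_k$$
is a subsolution of (2.1) in $B^+_{1/2}(\hat x_k)$, with $V=\hat\varepsilon_k^{-2s}W''(\hat u_k)\ge\kappa\hat\varepsilon_k^{-2s}$.

Fix $\eta>0$. Where $z\le\eta$, Lemma 2 gives $\psi_k\le C(\eta+\hat\varepsilon_k)^{2s}$. Where $z\ge\eta$, Lemma 3 gives $\psi_k\le o(1)$. Thus $\sup(\psi_k)_+\to0$. By Lemma 1, $\psi_k(\hat X_k)\le o(1)(\hat z_k+\hat\varepsilon_k)^{2s}$, which contradicts (3.3). ∎

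We also need a rough volume bound. For every $\alpha\in(0,1)$ there are $r_1$ and $C$ such that, for large $k$,
$$|\{\ell_k<r\}\cap D_R(x)|\le C(r/R)^\alpha R^n\qquad(x\in D_{r_1}(x_0),\ R\le r_1,\ r\ge\varepsilon_k). \tag{3.4}$$

To prove this, fix a small $\eta>0$. By Lemma 3(1) and a contradiction argument, there is $M$ with the following property. If $k$ is large, $y\in\mathcal T_k$ is close to $x_0$, and $R'\ge M\varepsilon_k$ is small, then $\mathcal T_k\cap D_{R'}(y)$ lies within distance $\eta R'$ of a hyperplane. This set is therefore covered by $C_n\eta^{1-n}$ balls of radius $\eta R'$ centred on it.

Choose $\eta$ so that $C_n\eta^{1-n}\le\eta^{\alpha-n}$, and iterate until the radius falls below $Mr$. For $r\le R$, this covers $\mathcal T_k\cap D_{2R}(x)$ by $C(R/r)^{n-\alpha}$ balls of radius $Mr$, and (3.4) follows. For $r>R$ it is trivial.

## 4. Limit weights and a Liouville theorem

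On $\overline{B^+_{r_0}(x_0)}$ put
$$m_k=|\nabla_xU_k|,\qquad \nu_k=\nabla_xU_k/m_k,\qquad \omega_k=z^am_k^2.$$
Call $P$ a *model* if, up to a horizontal rigid motion, a dilation and a positive factor, it is one of
$$A+Bz^{2s}\ \ (A,B\ge0,\ A+B>0),\qquad \partial_tS(x_n,z),\qquad \partial_tG(x_n,z).$$

We use the following standard observation twice.

**Translation argument.** Let $w$ be a solution of $\operatorname{div}(\omega\nabla w)=0$ in $\mathbb R^{n+1}_+$ with locally finite energy. Assume a homogeneous Dirichlet or Neumann condition, or a Robin condition with constant $V\ge0$. Suppose that $\omega$ is invariant in a horizontal direction, that $\int_{B_R^+}\omega w^2$ grows at most polynomially, and that $w$ is sublinear on each line in that direction. Then $w$ is invariant in that direction.

Indeed, let $\Delta_hw=w(\cdot+h)-w$ with $h$ in that direction. For large $R$, Caccioppoli's inequality gives
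$$\|\Delta_hw\|_{L^2(B_R^+,\omega)}\le|h|\,\|\nabla w\|_{L^2(B_{2R}^+,\omega)}\le C|h|R^{-1}\|w\|_{L^2(B^+_{4R},\omega)}.$$
Iterating and letting $R\to\infty$ gives $\Delta_h^jw=0$ for large $j$. So $i\mapsto w(X+ih)$ is a sublinear polynomial on $\mathbb Z$, and hence is constant.

**Lemma 5.** *Let $X_k=(x_k,z_k)\to(x_0,0)$ with $z_k>0$, and put*
$$\Psi_k(X)=\nabla_xU_k((x_k,0)+z_kX)/m_k(X_k).$$
*Along a subsequence, $\Psi_k\to Pe$ locally smoothly in $\{z>0\}$, where $P$ is a model and $e$ is a constant unit vector. In particular, $z_k|\nabla\nu_k(X_k)|\to0$. Moreover, for each $R$ and large $k$ in this subsequence,*
$$\int_{D_R}z^a|\Psi_k(x,z)|^2\,dx\le C_R\,z^{a/2-1}\qquad(0<z<R). \tag{4.1}$$

*Proof.* Put $\lambda_k=\varepsilon_k/z_k$. After passing to a subsequence, there are two cases.

*Case 1: $\rho_k(X_k)\le Cz_k$.* The convergence follows from Lemma 3, with $r_k=z_k$ and $y_k\in\mathcal T_k$ nearest to $x_k$. Put $y=z+\lambda_k$ and $\hat\ell_k(x)=\ell_k(x_k+z_kx)/z_k$. By (3.2), $|\Psi_k|\le Cy^{2s}(y+\hat\ell_k)^{-1-2s}$. A dyadic decomposition and (3.4) give
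$$\int_{D_R}|\Psi_k|^2dx\le C_R\sum_{j\ge0}y^{4s}(2^jy)^{\alpha-2-4s}\le C_Rz^{\alpha-2}.$$
Take $\alpha=1-a/2$ to obtain (4.1).

*Case 2: $z_k/\rho_k(X_k)\to0$.* On each bounded set, for large $k$, (3.2) gives
$$|\Psi_k|\asymp\Big(\frac{z+\lambda_k}{1+\lambda_k}\Big)^{2s},$$
with constants independent of the set. This proves (4.1). We may assume that $\lambda_k\to\lambda\in[0,\infty]$ and that $\Psi_k\to\Psi$ smoothly in $\{z>0\}$. Then $\operatorname{div}(z^a\nabla\Psi)=0$ and $0<|\Psi|\le C(1+z)^{2s}$.

If $\lambda=0$, then $|\Psi|\le Cz^{2s}$, and so $|\nabla\Psi|\le Cz^{2s-1}$. Thus $\Psi$ has locally finite energy and zero trace.

If $\lambda>0$, then $\Psi_k$ solves (2.1) with the uniformly bounded coefficient $V_k=\lambda_k^{-2s}W''(u_k(x_k+z_k\,\cdot))$. By Lemma 2, the oscillation of $u_k(x_k+z_k\,\cdot)$ on bounded sets is $O(z_k/\rho_k(X_k))$. Hence a subsequence of $V_k$ converges locally uniformly to a constant $V$. If $\lambda=\infty$, then $V=0$. If $\lambda<\infty$, then $\ell_k(x_k)>0$ for large $k$, so $V>0$. Caccioppoli's inequality bounds $\Psi_k$ in $H^1_{\rm loc}$, so $\Psi$ solves (2.1) with this $V$.

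In both situations, the translation argument shows that $\Psi$ depends only on $z$. Thus $\Psi=\mathbf A+\mathbf Bz^{2s}$ with constant vectors. The boundary condition gives either $\mathbf A=0$ or $2sd_s\mathbf B=V\mathbf A$. Hence $\Psi=Pe$ with $P$ a model. ∎

**Lemma 6.** *Let $P$ be a model, $\omega=z^aP^2$ and $0<\delta<a/4$. Suppose that $v\in C^1(\{z>0\})$ satisfies $|\nabla v|\le z^{-\delta}$, and that $\int\omega\nabla v\cdot\nabla\varphi=0$ for all test functions. Then $v$ is constant.*

*Proof.* The gradient bound gives $|v(X)-v(Y)|\le C|X-Y|^{1-\delta}$ on the closed half-space. By (3.1), $\omega z^{-2\delta}$ is locally integrable. We may therefore also test with $C^1$ functions $\varphi$ of bounded support satisfying $|\nabla\varphi|\le Cz^{-\delta}$: approximate them by $\varphi(x,z+\eta)$.

In particular, Caccioppoli's inequality holds for $v$ and its differences, and the translation argument applies. If $P=P(z)$, then $v=v(z)$, and the weak equation gives $\omega v'=0$.

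In the other two cases $v=v(t,z)$ with $t=x_n$, and we work in the half-plane. By (3.1), $vP\to0$ at infinity. We claim that $v$ is bounded. Choose $L>0$ such that $W''(g(t))>0$ for $|t|\ge L$, and let $M=\sup_{B_L^+}|v|$.

Suppose that $P=\partial_tS$. The functions $(\pm v-M)P$ solve $\operatorname{div}(z^a\nabla\,\cdot\,)=0$ outside $B_L^+$. They are nonpositive on the boundary of this region and tend to zero at infinity. The maximum principle gives $|v|\le M$.

Suppose that $P=\partial_tG$. Then $\omega$ is locally comparable to $z^a$. For $\eta>0$, the function $w=(v-M-\eta/P)_+$ lies in $H^1$, has bounded support, and vanishes on $B_L^+$. The equations for $v$ and $P$ give
$$\int\omega|\nabla w|^2=\eta\int z^a\nabla P\cdot\nabla w=-\frac\eta{d_s}\int_{\{z=0\}}W''(g)Pw\le0.$$
So $w=0$. Letting $\eta\downarrow0$, and repeating the argument for $-v$, proves the claim.

Finally, Caccioppoli's inequality in the half-plane and (3.1) give
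$$\int_{B_R^+}\omega|\nabla v|^2\le CM^2R^{-2}\int_{B_{2R}^+}\omega\le CM^2R^{a-2}\to0.\qquad∎$$

## 5. Uniform estimates for the normal, and proof of (A)

We drop the index $k$ when it is fixed. For $1\le i\le n$ let
$$T_i=\partial_{x_i}-\nu_i\,\nu\cdot\nabla_x.$$
On $\{z=0\}$ these are the tangential derivatives along the level sets of $u$. For a finite sequence of indices $I$, let $T^I$ be the corresponding composition.

Let $\mathcal P_j$ be the set of polynomials, with coefficients independent of $k$, in the components of $\nu$ and of $\nabla T^I\nu$ for $|I|\le j$. Here $\nabla$ includes $\partial_z$. For $j\ge1$ we have $T^I\nu\in\mathcal P_{j-1}$ when $|I|=j$. Commuting $T_i$ with $\nabla$ shows that $T_i\mathcal P_{j-1}\subset\mathcal P_j$.

The symmetry of $D_x^2U$ gives $\partial_im=\nu\cdot\nabla_x(m\nu_i)$. Hence
$$T_i\log\omega=2\,\nu\cdot\nabla_x\nu_i\in\mathcal P_0. \tag{5.1}$$
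This identity lets us differentiate tangentially without differentiating $W$.

**Lemma 7.** *Fix a large $k$. Each $v=T^I\nu$ is locally $C^{1,\alpha_0}$ in $B_{r_0}^+(x_0)$, up to the flat boundary. It satisfies, componentwise,*
$$\int\omega(\nabla v-F)\cdot\nabla\varphi=\int\omega f\varphi \tag{5.2}$$
*for all test functions. If $|I|=0$, then $F=0$ and $f=|\nabla\nu|^2\nu$. If $|I|=j\ge1$, then $F\in\mathcal P_{j-1}$ and $f=0$.*

*Proof.* Constants in this proof may depend on $k$. The function $m$ is positive and Hölder continuous, so $\omega\asymp z^a$.

*The case $|I|=0$.* Let $\psi=\nabla_xU$. Near any point choose $e$ with $\psi_e=\psi\cdot e>0$. Test (2.1) for $\psi_i$ with $\psi_e\varphi$, test it for $\psi_e$ with $\psi_i\varphi$, and subtract. This gives
$$\int z^a\psi_e^2\,\nabla(\psi_i/\psi_e)\cdot\nabla\varphi=0.$$
By (F6), $\psi/\psi_e$ is $C^{1,\alpha_0}$, and hence so is $\nu$.

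For vector-valued $\varphi$, test the system for $\psi=m\nu$ with $m(\varphi-(\varphi\cdot\nu)\nu)$. This is orthogonal to $\psi$, so the boundary term vanishes. The terms containing $\nabla m$ cancel. What remains is $\int\omega\,\nabla\nu:\nabla\varphi=\int\omega|\nabla\nu|^2\nu\cdot\varphi$.

*The induction step.* Assume the lemma up to order $j$. Then all elements of $\mathcal P_j$ are locally $C^{0,\alpha_0}$. Let $v$ be a component of $T^I\nu$ with $|I|=j$. Write $T=T_i=\xi\cdot\nabla$ and $J=\nabla v-F$.

We first show that $Tv\in H^1_{\rm loc}$. The field $\xi$ is $C^1$ and horizontal. Its local flow $\Phi_t$ preserves $z$ and satisfies $D\Phi_t=\mathrm{Id}+O(t)$. By (5.1), $\omega\circ\Phi_t=(1+O(t))\omega$. Since $TF\in\mathcal P_j$, we also have $F\circ\Phi_t=F+O(t)$.

Test (5.2) with $\varphi\circ\Phi_{-t}-\varphi$ and change variables on the left. The functions $\nabla v,F,f$ are locally bounded, and $\|\varphi\circ\Phi_{-t}-\varphi\|_{L^2(\omega)}\le C|t|\|\nabla\varphi\|_{L^2(\omega)}$. Therefore
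$$\Big|\int\omega\,\nabla(v\circ\Phi_t-v)\cdot\nabla\varphi\Big|\le C|t|\,\|\nabla\varphi\|_{L^2(\omega)}.$$
Take $\varphi=\chi^2(v\circ\Phi_t-v)$ with a cutoff $\chi$, and use $|v\circ\Phi_t-v|\le C|t|$. This bounds $(v\circ\Phi_t-v)/t$ in $H^1_{\rm loc}$, so $Tv\in H^1_{\rm loc}$.

Now test (5.2) with $T\varphi$, for smooth $\varphi$, and integrate by parts on horizontal slices. Put $q=\operatorname{div}\xi+T\log\omega\in\mathcal P_0$. We obtain $\int\omega(\nabla Tv-\tilde F)\cdot\nabla\varphi=0$, where
$$\tilde F_l=TF_l+\partial_l\xi\cdot\nabla v-qJ_l+J\cdot\nabla\xi_l-f\xi_l\in\mathcal P_j.$$
By (F6), $Tv\in C^{1,\alpha_0}_{\rm loc}$. ∎

Call a sequence of functions $w_k$ *tame* if for every $\delta>0$ there are $r,C>0$ such that $|w_k|\le Cz^{-\delta}$ in $B_r^+(x_0)$ for all large $k$. Sums and products of tame sequences are tame. Moreover,
$$w_k\in\mathcal P_j\text{ tame}\quad\Longrightarrow\quad z\nabla w_k\text{ tame}. \tag{5.3}$$

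To see this, note that $\Pi_k$ is comparable to a constant on each ball $B=B_{z/2}((x,z))$. So (3.2) and interior estimates give
$$|D^l\nu_k|\le C_lz^{-l}\quad\text{in }B^+_{r_0/2}(x_0). \tag{5.4}$$
Hence $z^l|D^lw_k|\le C_lz^{-N}$, with $N$ independent of $l$ and $k$. Now (5.3) follows by taking $l$ large in the interpolation inequality
$$z|\nabla w(x,z)|\le C_l\|w\|_{L^\infty(B)}^{1-1/l}\big(\|w\|_{L^\infty(B)}+z^l\|D^lw\|_{L^\infty(B)}\big)^{1/l}.$$

**Proposition 8.** *For every $I$, the sequence $\nabla T^I\nu_k$ is tame. Consequently, there is $r>0$ such that $T^I\nu_k$ is bounded in $C^{0,1/2}(\overline{B_r^+(x_0)})$ for large $k$.*

*Proof.* The second assertion follows from the first by integration, using (5.4) at one interior point.

We prove the first by induction on $j=|I|$. Let $v_k=T^I\nu_k$, and let $F_k,f_k$ be as in (5.2). The sequences $v_k$ and $F_k$ are tame. This is trivial for $j=0$, and for $j\ge1$ they belong to $\mathcal P_{j-1}$. By (5.3), $z\nabla v_k$ and $z\nabla F_k$ are tame.

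Suppose that $\nabla v_k$ is not tame. Then there are $\delta\in(0,a/4)$, a subsequence, and points $Y_k\to(x_0,0)$ such that $Q_k=z^\delta|\nabla v_k|$ satisfies $Q_k(Y_k)\to\infty$. Put $L_k=Q_k(Y_k)^{1/2}$.

Start at $Y_k$. Whenever possible, move from the current point $Y$ to a point within distance $L_k/Q_k(Y)$ where $Q_k$ is more than twice as large. The total displacement is at most $2/L_k$. By Lemma 7, $Q_k$ is bounded on $B^+_{r_0/2}(x_0)$ for each $k$, so the process stops. We obtain $X_k=(x_k,z_k)\to(x_0,0)$ with
$$N_k:=Q_k(X_k)\to\infty,\qquad Q_k\le2N_k\ \text{ on }B_{L_k/N_k}(X_k)\cap\{z>0\}.$$
Since $z\nabla v_k$ is tame, $z_kN_k\le C$. Thus $R_k=L_k/(z_kN_k)-1\to\infty$. Define
$$\tilde v_k(X)=\frac{v_k((x_k,0)+z_kX)-v_k(X_k)}{2N_kz_k^{1-\delta}}.$$
Then $|\nabla\tilde v_k|\le z^{-\delta}$ in $B^+_{R_k}$, and $|\nabla\tilde v_k(0,1)|=1/2$.

The function $\tilde v_k$ solves (5.2) with the weight $z^a|\Psi_k|^2$ of Lemma 5. The rescaled data satisfy
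$$|\tilde F_k|+z|\nabla\tilde F_k|\le CN_k^{-1}z^{-\delta},\qquad |\tilde f_k|\le2z_k|\nabla\nu_k(X_k)|\,z^{-2\delta}=o(1)\,z^{-2\delta}.$$
For the second bound, note that $\tilde f_k=0$ if $j\ge1$, while $|\tilde f_k|=2N_kz_k^{1-\delta}|\nabla\tilde v_k|^2$ if $j=0$.

By Lemma 5 and interior elliptic estimates, a subsequence of $\tilde v_k$ converges in $C^1_{\rm loc}(\{z>0\})$ to a function $v$. It satisfies $|\nabla v|\le z^{-\delta}$ and $|\nabla v(0,1)|=1/2$.

By (4.1), the strip $\{z<\eta\}$ contributes $O(\eta^{a/2-2\delta})$ to the weak formulation, uniformly in $k$. Hence $\int z^aP^2\nabla v\cdot\nabla\varphi=0$ for all test functions, including those that do not vanish on $\{z=0\}$. By Lemma 6, $v$ is constant. This is a contradiction. ∎

**Proof of (A).** In $\{z>0\}$ near $x_0$, (F3) and (3.2) give $\nu_k\to\nu_*=\nabla_xU_*/|\nabla_xU_*|$. By Proposition 8, $\nu_*$ extends continuously to a closed half-ball, on which the convergence is uniform.

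Choose coordinates with $x_0=0$ and $\nu_*(0)=e_n$. Take $\mathcal C=\{|x'|<r,\ |x_n|<r\}$ so small that $|\nu_k-e_n|\le1/10$ near $\overline{\mathcal C}$ for large $k$. Then $u_k$ is strictly increasing in $\mathcal C$ in every direction $(p,1)$ with $|p|\le4$.

By (F3), the level sets $\{u_k=\pm t_0\}$ contain points tending to $0$. Hence all level sets with $|t|\le t_0$ are $\frac14$-Lipschitz graphs $x_n=h_k^t(x')$ over $\{|x'|<r\}$, ordered in $t$. By (F3) they converge uniformly to a function $h$ whose graph is $\Sigma\cap\mathcal C$, and $E\cap\mathcal C$ is its epigraph.

Since $\partial_ih_k^t=-\nu_{k,i}/\nu_{k,n}$ on the graph, the convergence is in $C^1$. Thus $h\in C^1$, the inner normal of $E$ is $\nu_*$, and $\Sigma\cap\mathcal C\subset\mathrm{Reg}$. In particular, $\mathrm{Sing}$ is relatively closed in $\Omega$.

Proposition 8 now applies at every point of $\Sigma\cap\mathcal C$. For $w\in C^1$,
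$$\partial_i\big[w(x',h_k^t(x'))\big]=\Big(T_iw-\frac{\nu_{k,i}}{\nu_{k,n}}T_nw\Big)(x',h_k^t(x')).$$
So every derivative of $h_k^t$ is a polynomial in $1/\nu_{k,n}$ and the $T^I\nu_k$, evaluated on the graph. These derivatives exist by Lemma 7. They are locally bounded, uniformly in $t$ and large $k$, by Proposition 8 and a finite covering. This gives convergence in every $C^j_{\rm loc}$.

Finally, let $\Gamma_k=\{u_k=0\}\cap\Omega$. Let $\mathsf d_k$ be the signed distance to $\Gamma_k$, positive where $u_k>0$. Lemma 3(2) with $r_k=\varepsilon_k$, and a contradiction argument, show that points of $\mathcal T_k$ near $x_0$ lie within $C\varepsilon_k$ of $\Gamma_k$. Hence, near $x_0$ and for large $k$,
$$\ell_k\le|\mathsf d_k|\le\ell_k+C\varepsilon_k. \tag{5.5}$$
After shrinking $\mathcal C$, the gradient bounds in (A) follow from (3.2) and (5.5). ∎

## 6. Proof of (B)

The next estimate is due to Wang, Wei and Wu [WWW]. Part (A), which we proved for all admissible sequences, gives a short proof.

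**Lemma 9.** *Let $u$ solve (1.1) in $D_4$, with $|u|\le b$ and $\Theta_U(x,r)\le\Lambda$ whenever $D_r(x)\subset D_4$. For $\varepsilon\le r\le1$, the set $\mathcal T\cap\overline D_1$ is covered by $Cr^{1-n}$ balls of radius $r$, where $C=C(n,s,W,b,\Lambda)$.*

*Proof.* Let $N(u,r)$ be the least number of balls needed. Let $M(\eta)$ be the supremum of $r^{n-1}N(u,r)$ over all such $\varepsilon,u$ and all $r\in[\max(\varepsilon,\eta),1]$. It is finite for $0<\eta\leq 1$.

Suppose that $M(\eta_k)\to\infty$. Choose $(u_k,r_k)$ attaining at least half of $M(\eta_k)$. Then $\varepsilon_k\le r_k\to0$, and we may assume that $(u_k)$ is admissible in $D_4$.

The set $\mathrm{Sing}\cap\overline D_1$ is compact and $\mathcal H^{n-1}$-null. Cover it by finitely many balls $D_{R_i}(x_i)$ with $x_i\in\overline D_1$, $R_i\le1/4$ and $\sum R_i^{n-1}\le1/4$. The functions $u_k(x_i+R_i\,\cdot)$ satisfy the hypotheses of the lemma. So, for large $k$, the part of $\mathcal T_k$ in these balls is covered by at most $\frac14M(\eta_k)r_k^{1-n}$ balls of radius $r_k$.

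The rest of $\overline D_1$ is compact and avoids $\mathrm{Sing}$. There, by (A) and (5.5), $\mathcal T_k$ lies within $C\varepsilon_k$ of a fixed number of uniformly Lipschitz graphs. It is therefore covered by $C'r_k^{1-n}$ balls, with $C'$ independent of $k$. Thus $\frac12M(\eta_k)\le\frac14M(\eta_k)+C'$, a contradiction. ∎

Return to the sequence of the Theorem, and let $K\subset\Omega$ be compact. By (F2), Lemma 9 applies at all small scales near $K$, with one constant $\Lambda$. So there is $R_0\in(0,1)$ such that
$$|\{\ell_k<r\}\cap D_R(x)|\le CrR^{n-1}\qquad(x\in K,\ \varepsilon_k\le R\le R_0,\ r\ge\varepsilon_k).$$
A dyadic decomposition gives
$$\int_{D_R(x)}(1+\ell_k/\varepsilon_k)^{-p}\le C_pR^{n-1}\times\begin{cases}\varepsilon_k^p,&0<p<1,\\ \varepsilon_k|\log\varepsilon_k|,&p=1,\\ \varepsilon_k,&p>1.\end{cases} \tag{6.1}$$
By Lemma 2, the choices $p=1+2s$ and $p=4s$ yield
$$\int_{D_R(x)}|\nabla u_k|+\beta_k^{-1}\int_{D_R(x)}W(u_k)\le CR^{n-1}. \tag{6.2}$$
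Since $\mathcal H^{n-1}(\mathrm{Sing})=0$, no weak limit of $|\nabla u_k|\,dx$ or of $\beta_k^{-1}W(u_k)\,dx$ charges $\mathrm{Sing}$.

By Lemma 2, $\nabla u_k\to0$ locally uniformly off $\Sigma$. In a cylinder given by (A), $\nu_k\to\nu_*$ uniformly, and
$$\nabla u_k\,dx\rightharpoonup Du_*=2\nu_*\,\mathcal H^{n-1}\llcorner\Sigma.$$
Hence $|\nabla u_k|\,dx=\nu_k\cdot\nabla u_k\,dx\rightharpoonup2\mathcal H^{n-1}\llcorner\Sigma$ there. This identifies the limit on all of $\Omega$.

Finally, let $w_k=\chi(u_k-u_*)$ with $\chi\in C_c^\infty(\Omega)$. This sequence is bounded in $BV\cap L^\infty$, so
$$\|w_k(\cdot+y)-w_k\|_{L^p}^p\le C\min(|y|,\|w_k\|_{L^1}).$$
Multiply by $|y|^{-n-s'p}$ and integrate. For $0<s'p<1$, the integral tends to zero by dominated convergence. ∎

## 7. Proofs of (C) and (D)

In one dimension,
$$(-\Delta)^s\operatorname{sgn}(t)=c_s\operatorname{sgn}(t)|t|^{-2s},\qquad c_s=\gamma_{1,s}/s,$$
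and $c_{1/4}^2=2/\pi$.

**Lemma 10.** *As $t\to\pm\infty$,*
$$g(t)=\pm1\mp\Big(\frac{c_s}{W''(\pm1)}+o(1)\Big)|t|^{-2s}. \tag{7.1}$$
*If $x_k\to x_0\in\mathrm{Reg}$ and $t_k=\mathsf d_k(x_k)/\varepsilon_k$, then*
$$u_k(x_k)=g(t_k)+o\big((1+|t_k|)^{-2s}\big). \tag{7.2}$$

*Proof.* Let $y_k\in\Gamma_k$ be nearest to $x_k$, so that $x_k=y_k+\varepsilon_kt_k\nu_k(y_k)$. Since $\nu_k$ converges uniformly, the direction in Lemma 3 is $e=\nu_*(x_0)$. If $t_k$ is bounded, (7.2) follows from Lemma 3(2) with $r_k=\varepsilon_k$.

If $t_k\to\pm\infty$, rescale about $y_k$ by $r_k=\varepsilon_k|t_k|$. Then $\hat u_k\to\operatorname{sgn}(e\cdot x)$ almost everywhere, and $\hat x_k\to\pm e$. By Lemma 2, $\nabla\hat u_k$ is bounded near $\pm e$. Since $2s<1$, dominated convergence gives
$$-|t_k|^{2s}W'(u_k(x_k))=(-\Delta)^s\hat u_k(\hat x_k)\to\pm c_s.$$
Hence $u_k(x_k)=\pm1\mp(c_s/W''(\pm1)+o(1))|t_k|^{-2s}$. The same computation for $g$ proves (7.1), and (7.2) follows. ∎

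Put $\varpi(t)=|t|^{-2s}(1+|t|)^{-2s}$. For every $s\in(0,1/2)$,
$$\int_{-1}^1\varpi(r/\varepsilon_k)\,dr\le C\beta_k. \tag{7.3}$$

**Lemma 11.** *Let $s\ge1/4$, $\varphi\in C_c(\Omega\setminus\mathrm{Sing})$ and $A\in C(\mathrm{Reg})$. Let $q$ be measurable with $|q|\le C\varpi$, and assume that $|t|^{4s}q(t)\to q_\pm$ as $t\to\pm\infty$. Suppose that functions $q_k$ satisfy the following on $\operatorname{spt}\varphi$.*

1. *For every $\eta>0$ and large $k$, $|q_k|\le C_\eta\varepsilon_k^{4s}$ where $|\mathsf d_k|\ge\eta$.*
2. *Along any subsequence with $x_k\to x_0\in\Sigma$ and $t_k=\mathsf d_k(x_k)/\varepsilon_k\ne0$, we have $q_k(x_k)=A(x_0)q(t_k)+o(\varpi(t_k))$.*

*Then*
$$\beta_k^{-1}\int\varphi q_k\to\langle q\rangle\int_\Sigma A\varphi\,d\mathcal H^{n-1},$$
*where $\langle q\rangle=\int_{\mathbb R}q$ if $s>1/4$, and $\langle q\rangle=q_++q_-$ if $s=1/4$.*

*Proof.* The region $\{|\mathsf d_k|\ge\eta\}$ contributes $O(\varepsilon_k^{4s})=o(\beta_k)$. By a partition of unity, we may assume that $\varphi$ is supported in a cylinder from (A). Extend $A$ continuously to this cylinder.

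By (A), $\Gamma_k\to\Sigma$ in $C^2$. So, for small $\eta$ independent of $k$, we can use the coordinates $x=y+r\nu_k(y)$ with $y\in\Gamma_k$ and $|r|<\eta$. Their Jacobian is $1+O(\eta)$.

By hypothesis 2, replacing $\varphi q_k$ times the Jacobian by $\varphi(y)A(y)q(r/\varepsilon_k)$ makes an error of at most $o(1)\varpi(r/\varepsilon_k)$. Here $o(1)\to0$ uniformly as $k\to\infty$ and then $\eta\to0$. The conclusion follows from (7.3) and
$$\beta_k^{-1}\int_{-\eta}^\eta q(r/\varepsilon_k)\,dr\to\langle q\rangle.\qquad∎$$

**Proof of (C).** Let $s\ge1/4$. By Lemma 2, (5.5) and Lemma 10, we may apply Lemma 11 with $q_k=W(u_k)$, $q=W(g)$ and $A=1$. Here $q_\pm=c_s^2/(2W''(\pm1))$, so $\langle q\rangle=\sigma$. This identifies the limit on $\Omega\setminus\mathrm{Sing}$, and (6.2) excludes mass on $\mathrm{Sing}$.

Let $s<1/4$. At each point of $\Omega\setminus\Sigma$, Lemma 2 and the convergence $u_k\to u_*$ in $L^1_{\rm loc}(\mathbb R^n)$ give
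$$-\varepsilon_k^{-2s}W'(u_k)=(-\Delta)^su_k\to(-\Delta)^su_*.$$
Since $W(t)\sim W'(t)^2/(2W''(\pm1))$ as $t\to\pm1$, the claimed convergence holds almost everywhere. By Lemma 2 and (6.1), $\varepsilon_k^{-4s}W(u_k)$ is bounded in $L^p_{\rm loc}$ for $1<p<1/(4s)$. Vitali's theorem finishes the proof. ∎

**Proof of (D).** Put
$$Lv(x)=\frac{\gamma_{n,s}}2\int(v(x)-v(y))K_\zeta(x,y)\,dy,\qquad q_k=\varepsilon_k^{2s}(u_k-\bar u_k)\,L(u_k+\bar u_k).$$
The kernel $K_\zeta$ is symmetric and satisfies $|K_\zeta|\le C|x-y|^{-n-2s}$. It vanishes unless $x$ or $y$ lies in $\operatorname{spt}\zeta$. Factoring the difference of squares and using (F2) gives
$$\varepsilon_k^{2s}\,\delta\mathcal E(\bar u_k)[\zeta]=-\int W(u_k)\operatorname{div}\zeta-\int q_k. \tag{7.4}$$
The estimates in Step 1 also show that the integrals involved converge absolutely.

*Step 1: size.* Choose a cutoff $\varphi\in C_c(\Omega'\setminus\mathrm{Sing};[0,1])$ equal to $1$ near $\operatorname{spt}\zeta$. Where $\varphi\ne1$,
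$$|Lv(x)|\le C\|v\|_\infty(1+|x|)^{-n-2s}. \tag{7.5}$$
By Lemma 2 and (6.1), it follows that $\int(1-\varphi)|q_k|\le C\varepsilon_k^{4s}$.

Let $x\in\operatorname{spt}\varphi$ and $r=\min(1,|\mathsf d_k(x)|)$. On $D_{cr}(x)$, the function $\bar u_k$ is constant, and $|\nabla u_k|\le C/r$ by Lemma 2 and (5.5). Therefore $|L(u_k+\bar u_k)(x)|\le Cr^{-2s}$ and $|q_k(x)|\le C\varpi(r/\varepsilon_k)$.

By (A) and (7.3), $\int\varphi|q_k|\le C\beta_k$. Together with (6.2) and (7.4), this proves the first assertion of (D).

*Step 2: the limit.* Let $s\ge1/4$. Step 1 gives hypothesis 1 of Lemma 11. To check hypothesis 2, let $x_k\to x_0$ be as there. Rescale by $r_k=|\mathsf d_k(x_k)|$ about the nearest point of $\Gamma_k$.

Put $e=\nu_*(x_0)$ and $M=D\zeta(x_0)$. As functions of the difference variable $y$, the rescaled kernels converge pointwise to
$$K_M(y)=|y|^{-n-2s}\Big(2\operatorname{tr}M-(n+2s)\frac{y\cdot My}{|y|^2}\Big).$$

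Take $e=e_n$ and put $k_0(t)=\int_{\{y_n=t\}}|y|^{-n-2s}dy'=c|t|^{-1-2s}$. The integral of $(n+2s)y_iy_j|y|^{-n-2s-2}$ over $\{y_n=t\}$ is:

- $0$ if $i\ne j$, by symmetry;
- $k_0(t)$ if $i=j<n$, by integration by parts;
- $-tk_0'(t)=(1+2s)k_0(t)$ if $i=j=n$.

Thus $K_M$ and $A(x_0)|y|^{-n-2s}$ have the same integral over each such hyperplane, where
$$A=\operatorname{div}\zeta-2s\,\nu_*\cdot D\zeta\,\nu_*.$$

By (A), the rescaled $\bar u_k$ converge almost everywhere to $\operatorname{sgn}(e\cdot x)$. Along a subsequence, the rescaled $u_k$ also converge almost everywhere to a function of $e\cdot x$. This follows from Lemma 3, except when $r_k/\varepsilon_k\to0$, in which case the limit is $0$ by (F1). Both rescaled sequences are uniformly Lipschitz near $\hat x_k$. Dominated convergence therefore gives
$$r_k^{2s}L\bar u_k(x_k)=\tfrac12A(x_0)c_s\operatorname{sgn}t_k+o(1),$$
$$r_k^{2s}Lu_k(x_k)=\tfrac12A(x_0)\,r_k^{2s}(-\Delta)^su_k(x_k)+o(1).$$

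By (1.1) and (7.2), hypothesis 2 holds with
$$q(t)=\tfrac12\big(g(t)-\operatorname{sgn}t\big)\big(c_s\operatorname{sgn}(t)|t|^{-2s}-W'(g(t))\big).$$
By (7.1), this $q$ meets the conditions of Lemma 11. Write $\operatorname{div}\zeta=\operatorname{div}_\Sigma\zeta+\nu_*\cdot D\zeta\,\nu_*$. Then (7.4), part (C) and Lemma 11 give
$$\frac{\varepsilon_k^{2s}}{\beta_k}\delta\mathcal E(\bar u_k)[\zeta]\to-(\sigma+\langle q\rangle)\int_\Sigma\operatorname{div}_\Sigma\zeta-(\sigma+a\langle q\rangle)\int_\Sigma\nu_*\cdot D\zeta\,\nu_*. \tag{7.6}$$

*Step 3: the constant.* The number $\langle q\rangle$ depends only on $s$ and $W$. To find it, apply (7.6) to the planar solutions $u_k=g(x_n/\varepsilon_k)$, with $\Omega=D_2$ and $\Omega'=D_1$. Their energies are bounded, by (7.1) and their uniform local $BV$ bound.

In this case $\bar u_k$ differs from $\operatorname{sgn}x_n$ only outside $D_1$, and by at most $C\varepsilon_k^{2s}|x_n|^{-2s}$. Half-spaces are stationary, so (7.5) gives $\delta\mathcal E(\bar u_k)[\zeta]=O(\varepsilon_k^{2s})$. The left side of (7.6) therefore tends to zero.

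On a hyperplane, $\int_\Sigma\operatorname{div}_\Sigma\zeta=0$, while $\int_\Sigma\partial_n\zeta_n$ is arbitrary. Hence $\langle q\rangle=-\sigma/a$. Substituting into (7.6) removes the last term and gives the coefficient $-(\sigma+\langle q\rangle)=2s\sigma/(1-2s)$. ∎

## References

[AC] L. Ambrosio, X. Cabré, *Entire solutions of semilinear elliptic equations in $\mathbb R^3$ and a conjecture of De Giorgi*, J. Amer. Math. Soc. 13 (2000).

[BCN] H. Berestycki, L. Caffarelli, L. Nirenberg, *Further qualitative properties for elliptic equations in unbounded domains*, Ann. Scuola Norm. Sup. Pisa 25 (1997).

[CCS] X. Cabré, E. Cinti, J. Serra, *Stable solutions to the fractional Allen–Cahn equation in the nonlocal perimeter regime*, arXiv:2111.06285.

[CFS] M. Caselli, E. Florit-Simon, J. Serra, *Yau's conjecture for nonlocal minimal surfaces*, arXiv:2306.07100.

[CS] L. Caffarelli, L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. Partial Differential Equations 32 (2007).

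[DSV] S. Dipierro, J. Serra, E. Valdinoci, *Improvement of flatness for nonlocal phase transitions*, Amer. J. Math. 142 (2020); arXiv:1611.10105.

[FKS] E. Fabes, C. Kenig, R. Serapioni, *The local regularity of solutions of degenerate elliptic equations*, Comm. Partial Differential Equations 7 (1982).

[MSW] V. Millot, Y. Sire, K. Wang, *Asymptotics for the fractional Allen–Cahn equation and stationary nonlocal minimal surfaces*, Arch. Ration. Mech. Anal. 231 (2019); arXiv:1610.07194. Numbering follows the arXiv version.

[PQS] P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007).

[PSV] G. Palatucci, O. Savin, E. Valdinoci, *Local and global minimizers for a variational energy involving a fractional norm*, Ann. Mat. Pura Appl. 192 (2013).

[Si] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).

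[TTV] S. Terracini, G. Tortone, S. Vita, *Higher order boundary Harnack principle via degenerate equations*, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2301.00227.

[WW] K. Wang, Y. Wang, *Improvement of flatness for stationary nonlocal minimal surfaces*, arXiv:2612.16649.

[WWW] K. Wang, J. Wei, K. Wu, *Quantitative stratification for the fractional Allen–Cahn equation and stationary nonlocal minimal surface*, arXiv:2503.16829.
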